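# The pressure metric on the Hitchin component has finite diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed surface of genus at least 2 and every $d\ge3$, the $\mathrm{PSL}_d(\mathbb R)$ Hitchin component has finite diameter in the pressure metric of Bridgeman–Canary–Labourie–Sambarino. This answers a question of Bridgeman–Canary–Sambarino and disproves a conjecture of Canary. The main tool is a stretch path in Fock–Goncharov coordinates, run backwards.

## 1. Introduction

Let $S$ be a closed oriented surface of genus at least 2, and let $\Gamma=\pi_1S$. For $\rho$ in the Hitchin component $\mathrm{Hit}_d(S)$, let $\ell_\rho(\gamma)$ be the logarithm of the spectral radius of $\rho(\gamma)$. Let $h(\rho)$ be the entropy of this length function. Bridgeman, Canary, Labourie and Sambarino [BCLS] used $\ell_\rho$ to define the *pressure metric*. It is a $\mathrm{Mod}(S)$-invariant Riemannian metric that restricts to a multiple of the Weil–Petersson metric on the Fuchsian locus.

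**Previous work.** Bridgeman, Canary and Sambarino asked whether the Fuchsian locus is coarsely dense [BCS, Problem 6(a)]. Canary conjectured that some sequence diverges from it in this metric [Ca].

The strongest results I know of are due to Blayac, Hamenstädt, Marty and Monti [BHMM], for the related pressure metrics defined by regular symmetric Finsler norms. They prove that grafting rays from Fuchsian points have finite length. They also prove that, in genus $g\ge3$, the mapping class group of a subsurface of genus at most $g-2$ with connected boundary fixes a point of the completion. They ask whether the diameter is finite. Finite diameter is known for quasi-Fuchsian space [FHJZ]. A global fixed point in the completion is known for outer space of rank at least 4 [ACR].

We work throughout with the original metric of [BCLS].

**Main Theorem.** *For every $d\ge3$, the pressure metric on $\mathrm{Hit}_d(S)$ has finite diameter.*

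This fails for $d=2$. It follows from two results.

**Theorem A.** *Every point of $\mathrm{Hit}_d(S)$ lies within a uniformly bounded distance of one fixed $\mathrm{Mod}(S)$-orbit.*

**Theorem B.** *For $d\ge3$ there is a bounded sequence $\rho_n$ such that $\operatorname{dist}(\rho_n,\phi\rho_n)\to0$ for every $\phi\in\mathrm{Mod}(S)$.*

Indeed, Theorem B gives $\operatorname{dist}(o,\phi o)\le2\sup_n\operatorname{dist}(o,\rho_n)$ for all $o$ and $\phi$, so orbits are bounded.

**Method.** Carvajales, Dai, Pozzetti and Wienhard [CDPW] scale logarithmic Fock–Goncharov coordinates by $e^t$. They show that their lengths grow by at most a factor $e^t$. Under a shifting condition, these lengths are homogeneous up to a bounded error per triangle crossed. We prove versions of both properties for closed surfaces and all $d$, with control of two derivatives. The pressure metric ignores rescaling of lengths, so only the error contributes to the speed. This gives Theorem A.

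Theorem B uses the idea, present in [ACR, FHJZ, BHMM], that a subsurface of smaller entropy can be deformed cheaply. We combine it with cheap deformations near a cusp that carries almost all the entropy.

**Conventions.** We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for two-sided bounds. Unless stated otherwise, constants depend only on $S$, $d$ and the constants in the hypotheses. The norm $|\cdot|$ is the sup norm.

## 2. Background and coding

### 2.1 The pressure form

Fix a hyperbolic metric on $S$, and write geodesics of $\tilde S$ as pairs $(y^-,y^+)$. Let $\xi$ be the hyperconvex limit curve of $\rho$ [La]. Let $\xi^*(y)$ be a functional with kernel $\xi^{d-1}(y)$.

By [BCLS], $\ell_\rho$ is the period function of a positive Hölder function $f_\rho$ on $T^1S$, locally analytic in $\rho$. Let $m=m_\rho$ be the equilibrium state of $-hf_\rho$, scaled so that $\int f_\rho\,dm=1$. Write $m(\ell)=\int f\,dm$, and likewise for derivatives.

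The pressure form is the Hessian of $\rho'\mapsto h(\rho')m_\rho(\ell_{\rho'})/h(\rho)$ at its minimum $\rho'=\rho$. Differentiating the logarithm of this function along a path gives
$$\|\dot\rho\|^2=-\dot p-p^2+m(\ddot\ell),\qquad p:=m(\dot\ell)=-\dot h/h.\tag{1}$$
If $|p|\le\theta$ and $m(\ddot\ell)\le\theta$ on an interval $J$ with $|J|\le1$, then Cauchy–Schwarz gives
$$\operatorname{length}(\rho|_J)\le(3\theta|J|)^{1/2}.\tag{2}$$

We use two further facts.

* As a geodesic current, $dm=|\xi^*(y^-)\xi^1(y^+)|^{-h}d\bar\nu(y^-)\,d\nu(y^+)$, with unit representatives. Here $\nu$ and $\bar\nu$ are the non-atomic $h$-conformal measures for the norm cocycles of $\rho$ and its dual [Sa].
* We have $h\le h_{\max}:=2/(d-1)$ [PS].

### 2.2 Coordinates

Fix a pants decomposition $\mathcal P$ and orient its curves. Cut each pair of pants $P$ into two ideal triangles, each spiralling to all three boundary curves. Choose the spiralling so that every vertex in $\tilde S$ is the attracting endpoint of a lift of a curve of $\mathcal P$. The triangles accumulating on the two sides of such a lift then form one fan.

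Let $x_P\in\mathbb R^{d^2-1}$ be the logarithmic Fock–Goncharov coordinates of $P$. We use the following facts from [FG, §9], [BD], [Zh] and [La].

**(F1)** The Jordan projections $a_c$ of the three boundary curves are independent linear functions of $x_P$. We complete them by linear *internal* coordinates $q_P$. The point $x_P=0$ is the Fuchsian thrice-punctured sphere.

**(F2)** The flags at the ends of a cooriented side split $\mathbb R^d$ into lines, ordered from left to right. Take the basis of determinant $\pm1$ along these lines whose sum spans $\xi^1$ of the next vertex ahead. The change of basis across a triangle is upper triangular for a left turn and lower triangular for a right turn. All its minors are nonnegative. Each entry in its triangular part is a nonempty finite positive combination of exponentials of linear forms in $x_P$. Diagonal entries are single exponentials.

**(F3)** If $(y^-,y^+)$ crosses the side, the coordinates $v$ of $\xi^1(y^+)$ and $u$ of $\xi^*(y^-)$ are positive, after a choice of sign. By hyperconvexity, $v_{i+1}/v_i$ increases as $y^+$ moves right, and $u_{i+1}/u_i$ increases as $y^-$ moves left.

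One period of a fan consists of two triangles. Choose a side on each half of the fan at a lift of $c$. Let $V,V'$ be the period matrices at these sides in the direction of crossing, with diagonal parts $\Delta,\Delta^{-1}$. The unipotent limits $U=\lim V^n\Delta^{-n}$ and $U'=\lim\Delta^nV'^n$ relate the two bases to eigenbases of $\rho(c)$. So the change of basis across $c$ is $Ue^{z_c}U'$, with $z_c$ diagonal and traceless.

Grafting along $c$ translates $z_c$, and a Dehn twist adds $\pm a_c$. Hence $z_c$ differs from the closed-leaf coordinates of [BD] by a function of the $x_P$. So $(q_P,a_c,z_c)$ are global coordinates on $\mathrm{Hit}_d(S)$, subject only to $a_c$ lying in the open Weyl chamber. All matrix entries above are positive sums of exponentials, so each $\ell(\gamma)$ is convex in these coordinates, as observed by Gupta [Gu].

A *root of $c$* means the value of a positive root on $a_c$. Let $\epsilon_c$ be the sum of the simple roots $\alpha$ of $c$. If $P,P'$ are the pants adjacent to $c$, put
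$$K_P=1+|x_P|,\qquad H_c=K_P+K_{P'}+|z_c|+\max_\alpha\log(\epsilon_c/\alpha).$$

### 2.3 Switches and blocks

The following coding is a variant of Zhang's [Zh]. A *switch* $s$ of a geodesic is a cooriented side at which its turning direction changes, together with the order of the two turns. There are finitely many $\Gamma$-orbits of switches. The geodesics with switch $s$ form a box $I_s\times J_s$. Put $K_s=K_P$ if $s$ lies in $P$.

A *block* $b=(s,s')$ is a pair of consecutive switches, modulo $\Gamma$. It runs through one fan, at a curve $c$. Put $\kappa(b)=\max(K_s,K_{s'})$. There are two kinds of block.

* A *non-crossing* block has matrix $M_b=V^kV_0$. Here $k\ge0$, and $V_0$ is the identity or one triangle matrix.
* A *crossing* block has matrix $M_b=U\exp(\pm(z_c+ka_c)+l)U'$, up to reversing the order of the diagonal entries. Here $k\in\mathbb Z$, and $l$ belongs to a finite list of linear functions of $(x_P,x_{P'})$.

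There are boundedly many blocks for each $k$. A *word* is a path of blocks. A *loop* is a word that returns to the orbit of its first switch, and we identify it with an element of $\Gamma$. Closed geodesics other than the pants curves correspond to cyclic words. Any two switch orbits in $P$ are joined within $P$ by a bounded word with all $k\le1$, because the two turns generate $\mathrm{PSL}_2(\mathbb Z/2)$.

For a word $g$ from $s$ to $s'$, let $D(g)$ be the logarithm of the sum of the entries of its matrix $M_g$. Since $\det M_g=1$, we have $D(g)\ge0$. Let $u,v$ be the unit coordinate vectors of $y^-\in I_s$ at $s$ and of $y^+\in J_{s'}$ at $s'$. Then
$$D(g)-C(K_s+K_{s'})\le\log(uM_gv)\le D(g),\tag{3}$$
$$D(g)+D(g')-CK_{s'}\le D(gg')\le D(g)+D(g').\tag{4}$$
To see this, suppose the turns at $s$ are right and then left. By (F2), $u_1\ge e^{-CK_s}$, and the first row of $M_g$ dominates the others up to a factor $e^{CK_s}$. The other order of turns, the other end, and (4) are handled in the same way.

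Let $\nu_s=\int_{J_s}|v|^{-h}d\nu$, where now $v$ is the coordinate vector of a unit vector of $\xi^1(y^+)$. Define $\bar\nu_s$ dually. These numbers are $\Gamma$-invariant, and those belonging to one pair of pants agree up to factors $e^{CK_P}$. By (3),
$$m(I_s\times J_{s'})=\bar\nu_s\nu_{s'}\,e^{-hD(g)+O(K_s+K_{s'})}.\tag{5}$$
For a loop $g$ at $s$, a set $A\subset J_s$ and $y^-\in I_s$, the conditional measures satisfy
$$m(gA\mid y^-)=m(A\mid y^-)\,e^{-hD(g)+O(hK_s)}.\tag{6}$$

Let $\Sigma$ be the disjoint union of the boxes $I_s\times J_s$ over the switch orbits. On $\Sigma$, the current $m$ is a finite measure invariant under passing to the next switch. For a function $\varphi$ of blocks, let $m(\varphi)$ be its integral over $\Sigma$. Inequalities between $\ell(\gamma)$ and $\sum_{b\in\gamma}\varphi(b)$ pass to $m$, by closing up typical segments. Abramov's formula and the one-symbol bound for entropy give
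$$\sum_be^{-\varphi(b)}\le1\quad\Longrightarrow\quad h\le m(\varphi).\tag{7}$$

## 3. The Markov chain along a geodesic

Expand the entries of $M_b$ according to the chain of distinct indices visited in $V^k$, or in $U$ and $U'$. Then expand the triangle entries into exponentials. This gives boundedly many terms, which we call *types*. A type $\tau$ has an initial index, a final index and a weight
$$W_\tau=C_\tau\,e^{l_\tau+\zeta_\tau}S_\tau,\qquad S_\tau=\sum_ne^{-(n_1\beta_1+\dots+n_r\beta_r)}.\tag{8}$$
The terms in (8) are as follows.

* The constant $C_\tau>0$ and the linear form $l_\tau$ come from a finite list. The form involves the pants met by $b$, and also $z_c$ if $b$ is crossing.
* We have $\zeta_\tau=\pm k(a_c)_j$ for some $j$, with the sign depending only on $b$. For a non-crossing block this is the largest such value along the chain. For a crossing block, $j$ is the index at which $c$ is crossed.
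* The number $r\le d-1$ counts the jumps of the chain. The $\beta_i$ are the roots of $c$ between $j$ and the other indices of the chain.
* The sum is over $n\in\mathbb N^r$, with $\sum n_i\le k-r$ if $b$ is non-crossing.

Call $\tau$ *full* if $r=d-1$. We have
$$S_\tau\asymp\prod_i\min(1+k,\,1+1/\beta_i)\ \text{ (non-crossing)},\qquad S_\tau=\prod_i(1-e^{-\beta_i})^{-1}\ \text{ (crossing)}.\tag{9}$$
Put $\zeta_b=\max_j\big(\pm k(a_c)_j\big)\ge|k|\epsilon_c/d$. Define $\Lambda(b)$ and $w(b)$ by the following table.

| | $\Lambda(b)$ | $w(b)$ |
|---|---|---|
| non-crossing | $\log(1+\min(k,1/\epsilon_c))$ | $\kappa+\log(1+k)+k\epsilon_c$ |
| crossing | $\log(1+1/\epsilon_c)$ | $\kappa+\lvert z_c+ka_c\rvert+\max_\alpha\log(1+1/\alpha)$ |

In the non-crossing case, $\log(1+k)\le\Lambda+\log(1+k\epsilon_c)$. Equations (8) and (9) give $w\asymp\kappa+D$. They also give
$$D(b)\ge(d-1)\Lambda(b)+\zeta_b-C\kappa(b),\tag{10}$$
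where for a crossing block $\zeta_b$ is to be replaced by $\max_j\big(\pm(z_c+ka_c)_j\big)$.

Distinct loops at $s$ with the same number of blocks generate a free semigroup. Since $D$ is subadditive, any such family satisfies
$$\sum e^{-hD(g)}\le1.\tag{11}$$
Apply this to two bounded loops in $P$. Then apply it to the loops that turn $k\le1+1/\epsilon_c$ times around $c\subset\partial P$ and return by a fixed word. We obtain
$$h\gtrsim1/K_P,\qquad(d-1)h\ge1-\frac{CK_P}{\log(2+1/\epsilon_c)}.\tag{12}$$
The same bounds hold for the entropy of the restriction to any subsurface containing $P$.

Now fix a geodesic with switches $s_0,s_1,\dots$ and blocks $b_i=(s_{i-1},s_i)$. Let $Z_n=uM_{b_1}\cdots M_{b_n}v$, with $u,v$ as in (3). Expanding $Z_n$ and normalizing gives a probability $\mathbb P$ on sequences of types $\tau_i$ with matching indices $\sigma_i$ at $s_i$. This is a Markov chain, and its marginals do not depend on $n$. By (3),
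$$\mathbb P(\tau_i=\tau)\le W_\tau\,e^{C\kappa(b_i)-D(b_i)}.\tag{13}$$
We will use repeatedly that $\log\mathbb P(\tau_i)$ and $\log\mathbb P(\tau_i\mid\sigma_{i-1})$ have bounded $L^4(\mathbb P)$ norms. This holds because there are boundedly many types.

Along a path of representations, differentiate $Z_n$ with $u$ and $v$ frozen. Then for $j=0,1,2$,
$$m(\partial_t^j\ell)=\lim_n\frac1n\int_\Sigma\partial_t^j\log Z_n\,dm.\tag{14}$$
Indeed, the splitting $\xi^1(y^+)\oplus\xi^{d-1}(y^-)$ is dominated and holomorphic on a complex neighbourhood of $\rho$ [BCLS]. So $\log Z_n$ differs from the integral of $f_\rho$ along the segment by a holomorphic function bounded independently of the segment. Cauchy's estimates give (14).

With $X_i=\partial_t\log W_{\tau_i}$, we have
$$\partial_t\log Z_n=\sum\mathbb EX_i,\qquad\partial_t^2\log Z_n=\sum\mathbb E\dot X_i+\operatorname{Var}\Big(\sum X_i\Big).\tag{15}$$

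**Lemma 1.** *The type of a block $b$ is full with probability $1-O(e^{-\Lambda(b)})$. If $b$ is non-crossing, $k\ge d$ and $\epsilon_c\le1$, then with $u,v$ as in (3),*
$$uV^kV_0v\gtrsim e^{(d-1)\Lambda(b)+k\epsilon_c/d}\;uV^dV_0v.$$

*Proof.* We may assume that $\epsilon_c\le1$, and that $k\ge d$ in the non-crossing case, since otherwise $\Lambda\lesssim1$. By symmetry we may take $V$ upper triangular. Its diagonal entries are $\asymp1$, so nonnegativity of minors gives $V_{il}\lesssim V_{ij}V_{jl}$ for $i<j<l$.

Suppose $b$ is non-crossing, and absorb $V_0$ into $v$. The geodesic leaves the fan within the next period, and it entered within the previous one. So (F3) gives
$$\frac{v_i}{v_{i+1}}\le\frac{V_{id}}{V_{i+1,d}}\lesssim V_{i,i+1},\qquad\frac{u_{i+1}}{u_i}\le\frac{V_{1,i+1}}{V_{1i}}\lesssim V_{i,i+1}.$$
Hence every chain $i_0<\dots<i_r$ satisfies
$$u_{i_0}V_{i_0i_1}\cdots V_{i_{r-1}i_r}v_{i_r}\lesssim\Pi:=u_1V_{12}\cdots V_{d-1,d}v_d.$$
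Its contribution to $uV^kv$ is therefore $\lesssim\Pi e^{\zeta_\tau}S_\tau$. The full chain contributes $\asymp\Pi e^{\zeta_b}S_{\rm full}$. This proves the second assertion.

Write $\zeta_b-\zeta_\tau=k\beta$. Passing to the full chain adds $\beta$ to each $\beta_i$ in (9). This loses at most a factor $C(1+k\beta)^d\lesssim e^{k\beta}$. It also gains $d-1-r$ new factors, each $\gtrsim e^\Lambda$. The first assertion follows.

For a crossing block, use the same inequalities for $V$ and $V'$. Compare each chain with the full chain that crosses $c$ at the same index. Each new factor in (9) is again $\gtrsim e^\Lambda$. ∎

## 4. Adapted pants decompositions

Call $\rho$ *$\delta$-adapted at $P$* if every closed geodesic with a switch in $P$ has $\ell\ge\delta K_P$. Call it *$\delta$-adapted to $\mathcal P$* if this holds for all $P$. Below, "adapted" always means with a uniform $\delta$.

**Lemma 2.**

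1. *If $K_P\le C_0$, then $\rho$ is $\delta(C_0)$-adapted at $P$.*
2. *Every nonperipheral closed curve in $P$ has $\ell\gtrsim K_P$.*
3. *Every $\rho$ is adapted to some pants decomposition.*

*Proof.* (1) The matrix of the curve is a product of nonnegative matrices. The two triangles at the switch give a factor with all entries in $[e^{-CC_0},e^{CC_0}]$. Birkhoff's contraction theorem gives a definite gap between the top two eigenvalues. Since the determinant is 1, $\ell$ is bounded below.

(2) and (3). Let $F(x_P)$ be the sum of $\ell$ over the oriented boundary curves and figure-eight curves of $P$. The triangle matrices define $F$ on all of $\mathbb R^{d^2-1}$, where it is convex and positive. We claim that $F\gtrsim K_P$.

If not, $F$ is bounded on every ray in some direction $q\neq0$. The boundary terms force $q$ to be internal. Zhang's theorem [Zh, Theorem 1.1] says that if the $a_c$ stay fixed and the internal parameters of all pants diverge, then the length of every curve other than a multiple of a pants curve diverges. Applying it to a figure eight gives a contradiction.

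The function $\ell(\gamma)+\ell(\gamma^{-1})$ lies between $\ell(\gamma)$ and $d\,\ell(\gamma)$. It is the intersection number with a geodesic current [MZ]. For the rest of this proof, measure piecewise geodesic paths by their transverse measure for this current. Closed geodesics minimize this length.

Choose $\mathcal P=\{c_1,c_2,\dots\}$ greedily: each $c_j$ is a shortest simple closed geodesic disjoint from its predecessors. Let $\gamma$ have a switch in $P$ and length $L$. Suppose inductively that $c_1,\dots,c_j$ have length $\lesssim L$, starting with $j=0$. Let $Y$ be the component of their complement containing $P$.

Take a component of the graph $(\gamma\cap Y)\cup\partial Y$ that meets $\gamma$. It has length $\lesssim L$ and cannot be homotoped into $\partial Y$. Collapse a maximal tree, and discard trivial and parallel loops. This gives a bouquet of simple loops, each represented by a loop of length $\lesssim L$. There are finitely many such bouquets up to homeomorphism of $Y$.

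If $Y\ne P$, it follows that some nonperipheral simple curve of $Y$ is a bounded word in these loops. So $c_{j+1}$ has length $\lesssim L$, and the induction continues. When $Y=P$, the bouquet fills $P$. Then $K_P\lesssim F(x_P)\lesssim L$, which proves (3). The last step, applied to the graph $\gamma$ alone, proves (2). ∎

The next lemma is a version, with a separate scale for each pair of pants, of estimates in [Zh, MZ].

**Lemma 3.** *Let $\rho$ be adapted at $P$. A word $g$ with both ends in $P$ and $N$ switches in $P$ has $D(g)\ge(N/C-C)K_P$. If $\rho$ is adapted to $\mathcal P$, then*
$$\ell(\gamma)\asymp\sum_{b\in\gamma}w(b),\qquad m(w)\asymp1,\qquad m(J_{s_n}\mid y^-)\lesssim e^{-n/C}\,m(J_{s_0}\mid y^-)$$
*for every cyclic word $\gamma$, every word $s_0,\dots,s_n$ and every $y^-\in I_{s_0}$.*

*Proof.* Fix a vector of $\xi^1(y^+)$ for a geodesic following $g$. For each switch $s_i$ in $P$, let $\tilde v_i$ be its coordinates at the side just before $s_i$. The entries of $\tilde v_i$ agree up to factors $e^{CK_P}$.

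By pigeonhole, $N/C$ of these switches lie in one orbit and have vectors $\tilde v_i/|\tilde v_i|$ that agree entrywise up to a factor $e^{\delta K_P/2}$. For two of them with $i<j$, we have $\tilde v_i=G\tilde v_j$. Here $G\ge0$ represents a closed geodesic with a switch in $P$. The Collatz–Wielandt inequality gives
$$\delta K_P\le\log\operatorname{spr}G\le\log(|\tilde v_i|/|\tilde v_j|)+\delta K_P/2.$$
Summing over consecutive pairs and using (4) proves the first assertion.

Applying it to powers of $\gamma$ gives $\ell(\gamma)\gtrsim\sum_{s\in\gamma}K_s$. Then (4) gives $\ell\asymp\sum w$, and so $m(w)\asymp1$.

Finally, some orbit $s$ occurs $n/C$ times among $s_0,\dots,s_n$. Apply (6) to the loop between its first and last occurrences, and use $hK_s\gtrsim1$ from (12). ∎

**Lemma 4.** *Let $\rho$ be adapted to $\mathcal P$. Let $F_i$ be functions of $\tau_i$ and the geodesic, with $\|F_i-\mathbb EF_i\|_{L^4(\mathbb P)}\le A(b_i)$. Then*
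$$\int_\Sigma\operatorname{Var}\Big(\sum_{i=1}^nF_i\Big)dm\lesssim n\,m(A^2).$$

*Proof.* For $j\ge i+3$, let $\vartheta_{ij}$ be the total variation distance between the law of $(\sigma_i,\sigma_{j-1})$ and the product of its marginals. The Markov property and Hölder's inequality give
$$|\operatorname{Cov}(F_i,F_j)|\lesssim\big(A(b_i)^2+A(b_j)^2\big)\vartheta_{ij}^{1/2}.$$

Fix $s_i$ and $y^-\in I_{s_i}$. These determine $b_i$. Let $\bar\sigma(y^+)=\mathbb E\sigma_i\in[1,d]$, which is monotone in $y^+$ by (F3).

Let $M$ be the matrix from $s_i$ to $s_{j-1}$. Given $\sigma_{j-1}=l$, the law of $\sigma_i$ is proportional to $u_\sigma M_{\sigma l}$, where $u$ is taken at $s_i$. These laws increase stochastically with $l$, since the $2\times2$ minors of $M$ are nonnegative. The first and last columns of $M$ represent $\xi^1$ at the endpoints of $s_{j-1}$, which lie in the closure of $J_{s_{j-2}}$. So $\vartheta_{ij}$ is at most a constant times the oscillation of $\bar\sigma$ on $J_{s_{j-2}}$.

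The possible intervals $J_{s_{j-2}}$ are disjoint, so these oscillations sum to at most $d$. By Lemma 3, the conditional mean of $\vartheta_{ij}$ given $y^-$ is $\lesssim e^{-(j-i)/C}$. Hence
$$\int A(b_i)^2\vartheta_{ij}^{1/2}dm\lesssim e^{-(j-i)/C}m(A^2).$$
The term with $A(b_j)$ is treated symmetrically, by conditioning on $y^+$. Summing over $i$ and $j$ finishes the proof. ∎

## 5. The speed of a near-stretch path

Call a block *small* if it is non-crossing, lies in a pair of pants with $|x_P|\le1$, and has $k\le|x_P|^{-1/2}$.

**Lemma 5.** *Suppose $|x_P|\le1$. The blocks that start in $P$ and are not small have total $m$-measure $\lesssim|x_P|^{1/2}m(\Sigma)$. Moreover, $0\le\log(h_{\max}/h)\lesssim|x_P|^{1/2}$.*

*Proof.* Put $N=|x_P|^{-1/2}$. By (12), we may assume $N$ is large. Fix a switch $s$ in $P$.

A word of $n\le N$ small blocks crosses $O(N^2)$ triangles. So its value of $D$ is within $O(1)$ of its value at $x_P=0$. At that point the triangle matrices are symmetric powers of the two elementary matrices of $\mathrm{SL}_2(\mathbb Z)$. Thus $e^{-h_{\max}D}$ is comparable to the Gauss measure of a continued fraction cylinder, whose digits are the numbers of triangles in the blocks.

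The Gauss measure of the set where one of the first $n$ digits exceeds $N$ is $O(n/N)$. Hence, for each $n\le N/C$, the words of $n$ small blocks starting at $s$ satisfy $\sum e^{-h_{\max}D}\gtrsim1$. Close these words up with boundedly many small blocks. Since $h\le h_{\max}$, the loops $g$ at $s$ made of small blocks satisfy $\sum e^{-hD(g)}\gtrsim N$.

Let $A\subset J_s$ be the set where the first block is not small. The sets $gA$ are disjoint in $J_s$. So (6) gives $m(A\mid y^-)\lesssim m(J_s\mid y^-)/N$, which is the first assertion.

The construction also gives a family of loops with a common number $n\asymp N$ of blocks, with $\sum e^{-h_{\max}D}\gtrsim1$ and $D\gtrsim N$. By (11), $(h_{\max}-h)N\lesssim1$. ∎

A smooth path is a *near-stretch* if the following hold at each time.

* **(S1)** $|\dot q_P-q_P|+|\ddot q_P-\dot q_P|\lesssim\min(1,|x_P|)$ and $|\dot z_c-z_c|+|\ddot z_c-\dot z_c|\lesssim1$.
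* **(S2)** For each simple root $\alpha$ of $c$, put $B=\log(\epsilon_c/\alpha)$ and $\psi=\dot\alpha/\alpha-1$. Then $|\psi+B|+|\dot\psi-\psi|\lesssim H_c^{1/3}$. Moreover, either $\psi=\dot\psi=0$ or $H_c^{1/3}\lesssim1+B$.
* **(S3)** $|z_c|\lesssim1+|z_c+ka_c|$ for all $k\in\mathbb Z$.

By (S3), every block has $|k|\epsilon_c\lesssim w$, and crossing blocks have $H_c\lesssim w$.

By (S2), the quantities $\dot\alpha-\alpha$ and $\ddot\alpha-\dot\alpha$ either vanish, or are $O(\alpha(1+B)^2)$ with $H_c\lesssim(1+B)^3$. Since $\alpha=\epsilon_ce^{-B}$, every root $\beta$ of $c$ satisfies
$$|\dot\beta-\beta|+|\ddot\beta-\dot\beta|\lesssim\beta^{3/4}\epsilon_c^{1/4}/H_c\lesssim\min(1,\epsilon_c).\tag{16}$$

The quantity $Y=\partial_t\log W_\tau-\log W_\tau$ measures the failure of homogeneity.

**Lemma 6.** *Along a near-stretch, each block has a number $\eta_b=O(w/H_c)$ such that*
$$\|Y+(d-1)\Lambda-\eta_b\|_{L^4(\mathbb P)}\lesssim w^{1/3},\qquad|\dot Y|\lesssim w^{2/3}+|k|\,|\ddot a_c-\dot a_c|.$$

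*Proof.* We treat the factors of (8) separately. By (S1) and (16), the factor $C_\tau e^{l_\tau}$ contributes $O(1)$ to both $Y$ and $\dot Y$.

*The factor $e^{\zeta_\tau}$.* It contributes at most $|k|\,|\ddot a_c-\dot a_c|$ to $|\dot Y|$. Put $\eta_b=\dot\zeta_b-\zeta_b$, which is $O(w/H_c)$ by (16). Write $\zeta_b-\zeta_\tau=|k|\beta$, where $\beta$ is a root or zero. By (9),
$$\log S_\tau\le(d-1)\Lambda+C(H_c+\log2w).$$
So (10) and (13) give
$$|k|\beta\le C(H_c+\log2w)-\log\mathbb P(\tau).$$
By (16), the contribution to $Y-\eta_b$ is $O\big((|k|\beta)^{3/4}w^{1/4}/H_c\big)$. Its $L^4$ norm is therefore $\lesssim w^{1/3}$.

*The factor $S_\tau$, non-crossing case.* By (9), $\log S_\tau=r\Lambda+O(\log2w)$. Normalize the terms of $S_\tau$ to a probability on the vectors $n$. Given the other coordinates, $n_i$ is a truncated geometric variable, so $n_i\beta_i$ has bounded moments. By (16),
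$$n_i(|\dot\beta_i|+|\ddot\beta_i|)\lesssim n_i\beta_i+(n_i\beta_i)^{3/4}w^{1/4}.$$
Hence $|\partial_t\log S_\tau|\lesssim w^{1/4}$ and $|\partial_t^2\log S_\tau|\lesssim w^{1/2}$.

*The factor $S_\tau$, crossing case.* Write $(1-e^{-\beta})^{-1}=G(\beta)/\beta$, where $G(\beta)\asymp1+\beta$. Then $\log G=O(\log H_c)$, and its first two $t$-derivatives are bounded, by (16).

Write $\beta=\sum\alpha_i$ as a sum of simple roots, and put $\pi_i=\alpha_i/\beta$. By (S2),
$$\psi_i=\log(\beta/\epsilon_c)+\log\pi_i+O(H_c^{1/3}).$$
Since $\partial_t\log\beta=1+\sum\pi_i\psi_i$, we get
$$\partial_t\log\beta-\log\beta=-\log\epsilon_c+O(H_c^{1/3})=\Lambda+O(H_c^{1/3}).$$
The derivative of the left side is $\sum\pi_i(\dot\psi_i-\psi_i)+\operatorname{Var}_\pi(\psi)-1$, which is $O(H_c^{2/3})$.

In both cases, $S_\tau$ contributes $-r\Lambda+O(w^{1/3})$ to $Y$ and $O(w^{2/3})$ to $\dot Y$. Finally, $\|(d-1-r)\Lambda\|_{L^4}\lesssim1$ by Lemma 1. ∎

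Put
$$K_*=\min_PK_P,\qquad R=\max_{c\subset\partial P}\frac{\log(2+1/\epsilon_c)}{K_P}.$$

**Proposition 7.** *Along an adapted near-stretch,*
$$|p|\lesssim1,\qquad1-p\lesssim R+K_*^{-2/3},\qquad p\lesssim R^{-1}+K_*^{-2/3},\tag{17}$$
$$m(\ddot\ell-\dot\ell)\lesssim\sum_P\min(|x_P|,|x_P|^{-1})^{1/6}+\sum_c\frac{|\ddot a_c-\dot a_c|}{\epsilon_c}.\tag{18}$$

*Proof.* Up to boundary terms, $\log Z_n$ is $\sum\mathbb E\log W_{\tau_i}$ plus the Shannon entropy of the chain, which is $O(n)$. So (14), (15), Lemma 6 and $m(w)\lesssim1$ give
$$1-p=(d-1)m(\Lambda)+O(K_*^{-2/3}).$$
The first two bounds in (17) follow, since $\Lambda\lesssim\min(1,R)\,w$.

We have $e^{-\Lambda}\le(1+k\epsilon_c)/(1+k)$ for non-crossing blocks, and $e^{-\Lambda}\le\min(1,\epsilon_c)$ for crossing blocks. Hence $\sum_be^{-\Lambda-Cw^{1/3}}\le1$ for large $C$. By (7),
$$(d-1)h\le1-p+O(K_*^{-2/3}).$$
Together with (12), this gives the third bound.

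For (18), we must estimate $\sum\mathbb E\dot Y_i+\operatorname{Var}(\sum X_i)$. On a small block, (8) directly gives
$$|X|+|\dot X|\lesssim(1+k)|x_P|\lesssim|x_P|^{1/2}.$$

On the other blocks, write $X_i=Y_i+\log W_{\tau_i}$. Let $v^i$ be the unit coordinate vector of $\xi^1(y^+)$ at $s_i$. Then
$$\log W_{\tau_i}=\log\mathbb P(\tau_i\mid\sigma_{i-1})+\log v^{i-1}_{\sigma_{i-1}}-\log v^i_{\sigma_i}+\text{const}.$$
The middle terms telescope along each run of blocks that are not small. The two terms at the ends of the whole word do not affect the limit (14). Any other remaining term sits at a switch adjacent to a small block. There $K_s\le2$, so $\mathbb P(\sigma_i)\lesssim v^i_{\sigma_i}$, and the term has bounded $L^4$ norm. We assign it to the adjacent block of the run.

Lemma 4 therefore applies with $A=C|x_P|^{1/2}$ on small blocks and $A=Cw^{1/3}$ on the others. The terms $|k|\,|\ddot a_c-\dot a_c|$ give the last sum in (18), because $|k|\epsilon_c\lesssim w$.

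It remains to integrate $w^{2/3}$ over the blocks that are not small and start in a given $P$. If $|x_P|\ge1$, then $w^{2/3}\le w|x_P|^{-1/3}$. If $|x_P|\le1$, Lemma 5 and Hölder's inequality bound the integral by $C|x_P|^{1/6}$. ∎

**Lemma 8.** *On an interval $[t_0,t_1]$, let $\chi(t)=\exp(-\min(t-t_0,t_1-t)/6)$. Suppose that $|p|\lesssim1$ and $m(\ddot\ell-\dot\ell)\lesssim\chi$. Suppose also that one of the bounds*
$$1-p\lesssim\chi,\qquad p\lesssim\chi,\qquad\log(h_{\max}/h)\lesssim\chi$$
*holds throughout. Then the path has length $\lesssim1$, independently of $t_1-t_0$.*

*Proof.* Let $\omega=(e^{-(t-t_0)/12}+e^{-(t_1-t)/12})^{-1}$. Then $\int\omega^{-1}\lesssim1$ and $\int\omega\chi\lesssim1$. Also $|\dot\omega|,|\ddot\omega|\le\omega$, and $\omega\le1$ at both ends.

By (1), $\|\dot\rho\|^2\le-\dot p+p-p^2+C\chi$. Moreover $p-p^2\le\min(p,1-p)$. Integration by parts gives
$$\int\omega\|\dot\rho\|^2\le C+\min\Big(\int(\omega-\dot\omega)(1-p),\ \int(\omega+\dot\omega)p\Big).$$
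This is bounded in the first two cases. In the third, integrate by parts again, using $p=\partial_t\log(h_{\max}/h)$. Cauchy–Schwarz finishes the proof. ∎

## 6. Proof of Theorem A

Let $\rho$ be adapted to $\mathcal P$, as in Lemma 2. Change the coordinates by Dehn twists so that $|z_c|\le|z_c+ka_c|$ for all $k$. Let $\mathbf o$ be the point with $q_P=0$, $z_c=0$ and all simple roots equal to 1. We will join $\rho$ to $\mathbf o$ by a path of length $\lesssim1$. This proves Theorem A, because there are finitely many coordinate systems up to $\mathrm{Mod}(S)$.

**Step 1: the path.** A superscript $0$ denotes a value at $\rho$. For $t\le0$, put $\lambda=e^t$ and $\mu_c=\max(\lambda,1/H_c^0)$. Define
$$q_P=\lambda q_P^0,\qquad z_c=\lambda z_c^0,\qquad\alpha=\lambda\epsilon_c^0e^{-\hat B},$$
where for each simple root $\alpha$ of $c$,
$$\hat B=\max\Big(\mu_cB^0,\ \min\big(B^0,(\mu_cH_c^0)^{1/3}\big)\Big).$$
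This is the reversed stretch path, with a correction for roots that are very small compared with $\epsilon_c$. It is smooth except at boundedly many times.

Since $\mu_cB^0\le\hat B\le B^0$, we have
$$\epsilon_c\asymp\lambda\epsilon_c^0,\qquad B=\hat B+O(1),\qquad|x_P|\asymp\lambda|x_P^0|,\qquad H_c\asymp\mu_cH_c^0.$$
Condition (S1) is immediate. For (S2), note that $\psi=-\partial_t\hat B$. On each smooth piece one of the following holds, and each implies (S2):

* $\hat B$ is constant and at most $(\mu_cH_c^0)^{1/3}$;
* $\hat B=(\lambda H_c^0)^{1/3}\ge1$;
* $\hat B=\lambda B^0\ge(\lambda H_c^0)^{1/3}\ge1$.

If $\hat B\ne B^0$, then $\hat B\ge(\mu_cH_c^0)^{1/3}$. Hence
$$|a_c-\lambda a_c^0|\lesssim\epsilon_c/H_c.\tag{19}$$
Condition (S3) is clear when $|k|\epsilon_c$ is a large multiple of $|z_c|$. Otherwise (19) gives $|k|\,|a_c-\lambda a_c^0|\lesssim1$, and (S3) follows from the normalization at $t=0$.

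**Step 2: the path stays adapted.** For each simple root, $\alpha\le\max(1,\lambda\epsilon_c^0)(\alpha^0)^\lambda$. So (8), (9) and (19) give, for every type,
$$\lambda\log W_\tau^0-\log W_\tau\lesssim\log2\kappa+|k|\epsilon_c/H_c\lesssim w\kappa^{-1/2}.$$
Apply the inequality $(\sum y_i)^\lambda\le\sum y_i^\lambda$ to the traces of the powers of a cyclic word $\gamma$. This gives our version of the Lipschitz property of stretch paths:
$$\lambda\ell^0(\gamma)\le\ell(\gamma)+C\sum_{b\in\gamma}w\kappa^{-1/2}.$$

By (4), $\sum w\lesssim\ell(\gamma)+\sum K_s$. By Lemma 3 at $t=0$, we have $\sum K_s\lesssim\lambda\ell^0(\gamma)+\sum1$. Therefore
$$\sum w\le C_1\ell(\gamma)+C_1\sum w\kappa^{-1/2}.$$
The blocks with $\kappa\ge4C_1^2$ can be absorbed into the left side.

For the other blocks, cut $\gamma$ only at switches with $K_s<4C_1^2$. The number of these switches is $\lesssim\ell(\gamma)$, by Lemma 2(1) and Lemma 3. So by (4), these blocks contribute $\lesssim\ell(\gamma)$. Thus $\sum w\lesssim\ell(\gamma)$, and the path is uniformly adapted.

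**Step 3: its length is bounded.** Put
$$\tilde R=\max_{c\subset\partial P}\frac{\log(2+1/(\lambda\epsilon_c^0))}{\lambda|x_P^0|}.$$
The function $\lambda\tilde R$ is nonincreasing in $\lambda$. So there is $t_*\in\mathbb R$ with $\tilde R\le e^{t_*-t}$ for $t\ge t_*$, and $\tilde R\ge e^{t_*-t}$ for $t\le t_*$.

Cut any compact piece of the path at its corners, at $t_*$, and at the times $-\log|x_P^0|$ and $-\log H_c^0$. This gives boundedly many intervals. We check Lemma 8 on each.

The term $|\ddot a_c-\dot a_c|/\epsilon_c$ is $O(1/(\lambda H_c^0))$ when $\lambda H_c^0>1$, and zero when $\lambda H_c^0<1$. So (18) gives $m(\ddot\ell-\dot\ell)\lesssim\chi$.

If some $\lambda|x_P^0|\le1$ on the interval, then Lemma 5 and (12) give $\log(h_{\max}/h)\lesssim\chi$. Otherwise $K_*^{-2/3}\lesssim\chi$ and $R\asymp\tilde R$. In that case (17) gives $1-p\lesssim\chi$ if $t\ge t_*$, and $p\lesssim\chi$ if $t\le t_*$. Hence the whole path has length $\lesssim1$.

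**Step 4: reaching $\mathbf o$.** For small $\lambda$, the path is a linear ray $\lambda\mathbf x$ in the coordinates, with all $B\lesssim1$. Choose $\theta>0$ so that $\mathbf x-\theta\mathbf o$ has positive roots. Then fix $\lambda$ so small that $\lambda|\mathbf x|\le(\lambda\theta)^{1/2}\le1/2$. Continue along
$$t\longmapsto\lambda(\mathbf x-\theta\mathbf o)+e^t\mathbf o,\qquad\log(\lambda\theta)\le t\le0.$$

On this path $H_c\lesssim1$, $|\psi|,|\dot\psi|\le1$ and $\ddot a_c=\dot a_c$. So it is a near-stretch, and it is adapted by Lemma 2(1). Moreover $|x_P|\lesssim e^t+(\lambda\theta)^{1/2}\lesssim\chi^6$. By Lemma 5, Proposition 7 and Lemma 8, its length is $\lesssim1$. It ends in a fixed compact set containing $\mathbf o$. ∎

**Corollary 9.** *For fixed $\mathcal P$ and $\delta$, the representations that are $\delta$-adapted to $\mathcal P$ form a bounded set.*

*Proof.* They lie within bounded distance of an orbit of the group generated by the Dehn twists about $\mathcal P$. This group fixes the maximally noded surface of $\mathcal P$ in the Weil–Petersson completion [Ma]. So its orbits are bounded. ∎

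## 7. Proof of Theorem B

Let $Z=\operatorname{diag}(d-2,-2,\dots,-2,d-2)$. It is nonzero because $d\ge3$, and it is orthogonal to the Fuchsian direction $(d-1,d-3,\dots,1-d)$. To *graft by $t$* along $c$ means to add $tZ$ to $z_c$.

Graft a Fuchsian representation of a subsurface by $t$ along a multicurve. The contragredient of the result is the grafting by $-t$. So convexity gives
$$d\,\ell_t(\gamma)\ge\ell_t(\gamma)+\ell_t(\gamma^{-1})=\ell_t(\gamma)+\ell_{-t}(\gamma)\ge2\ell_0(\gamma).\tag{20}$$

Let $c_0$ cut $S$ into a one-holed torus $Y_1$ and a surface $Y_2$. Using Humphries' generators [FM], choose a nonseparating curve $c_1\subset Y_1$ and a curve $c_0'$ with these properties:

* $c_0'$ misses $c_1$ and meets $c_0$ twice;
* $\mathrm{Mod}(S)$ is generated by the twist about $c_0'$ and finitely many twists supported in $Y_1$ or $Y_2$.

Let $Q$ be the four-holed sphere filled by $c_0\cup c_0'$. Two of its boundary components are copies of $c_1$, and $c_0'$ separates them. Choose a pants decomposition $\mathcal P$ containing $c_0$ and $\partial Q$. Replace $c_0$ by $c_0'$ to obtain $\mathcal P'$. Write $\rho^T$ for $\rho$ grafted by $T$ along $c_0$.

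### 7.1 Deforming the side of smaller entropy

**Lemma 10.** *Let $\rho_t$, $t\in[0,1]$, be a piecewise smooth path with $a_{c_0}$ constant and in the Fuchsian direction. Suppose that $\rho_t|Y_1$ is constant, and that $h(\rho_t|Y_2)<h(\rho_t|Y_1)$ for all but finitely many $t$. Then the length of $t\mapsto\rho_t^T$ tends to 0 as $T\to\infty$. The same holds with $Y_1$ and $Y_2$ exchanged.*

*Proof.* Here constants may depend on the path, but not on $T$. All $K_P$ and all roots are $\asymp1$, so $\rho_t^T$ is adapted. Blocks crossing $c_0$ have $w\gtrsim T$. So their total measure $F$ is $\lesssim1/T$.

We estimate $X=\partial_t\log W_\tau$ on each kind of block.

* On blocks inside $Y_1$, we have $X=0$.
* On blocks crossing $c_0$, we have $|X|,|\dot X|\lesssim1$.
* On blocks inside $Y_2$, we have $|X|,|\dot X|\lesssim w$ and $X=\dot\zeta_b+O(1+\zeta_b-\zeta_\tau)$. By (13), $\mathbb P(\tau)\lesssim e^{\zeta_\tau-\zeta_b}$. So $\|X-\mathbb EX\|_{L^4}\lesssim1$.

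By (15) and Lemma 4,
$$|p|,\ m(\ddot\ell)\lesssim F+m(w\mathbf 1_{Y_2})\lesssim1.$$
By (2), small neighbourhoods of the exceptional times contribute arbitrarily little length, uniformly in $T$.

Outside these neighbourhoods, $h\ge h(\rho_t|Y_1)$ exceeds $h(\rho_t|Y_2)$ by a fixed amount. Hence $\sum(1+D(g))e^{-hD(g)}\lesssim1$, where the sum is over words $g$ in $Y_2$. Fix the two crossing blocks that bound an excursion into $Y_2$. By (4) and (5), the conditional probability that the excursion is $g$ is $\asymp e^{-hD(g)}$. So $m(w\mathbf 1_{Y_2})\lesssim F\lesssim1/T$, and (2) finishes the proof. ∎

Let $K$ be large. From now on, constants are independent of $K$. Call a representation of $\pi_1Y_i$ *standard* if it is obtained as follows. Take a hyperbolic structure with boundary length $100K$ and all interior curves of $\mathcal P$ of length $\asymp K$. Then graft it by $K^2$ along these interior curves.

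**Lemma 11.** *Let $\phi$ be one of the chosen generators supported in $Y_i$. Every standard representation is joined to its image under $\phi$ by a path with $a_{c_0}$ constant and entropy $\lesssim1/K$.*

*Proof.* In a standard representation, $K_P\asymp K$. Curves crossing an interior pants curve have $\ell\gtrsim K^2$, by (4) and (10). All other curves have $\ell\gtrsim K$, by Lemma 2(2). So the proof of Lemma 3 applies inside $Y_i$. After recentring $k$, we have $w\gtrsim K(1+|k|)$, so the entropy is $\lesssim1/K$. Any two standard representations are joined through standard ones, by interpolating Fenchel–Nielsen coordinates. It therefore suffices to treat one of them.

The spine construction equivariantly identifies the Teichmüller space of $Y_i$ with boundary length $L$ with the space of marked metric ribbon graphs of perimeter $L$ [Lu]. Hyperbolic lengths are at least the graph lengths, and their ratio tends to 1 as a fixed graph is scaled up [ABC+].

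Fix a ribbon graph $G$ and a path from $G$ to $\phi G$, and scale them to perimeter $100K$. The resulting hyperbolic structures have entropy $\lesssim1/K$. On the first of them, the pants curves have length $\asymp K$. Grafting it gradually produces a standard representation, and by (20) the entropy stays $\lesssim1/K$. At the other end, use the image of this grafting path under $\phi$. ∎

### 7.2 The sequence

For $0<\theta\le K$, take a hyperbolic structure on $S$ in which $c_1$ has length $\theta$, the curve $c_0'$ has length $K$, and the other curves of $\mathcal P'$ have length $10K$.

In each half of $Q\setminus c_0'$, the shortest essential arc from $c_0'$ to itself has length $9K+O(1)$, by hyperbolic trigonometry. So every closed geodesic in $Q$ that crosses $c_0'$ has length $\gtrsim K$, whatever the twist. The length of $c_0$ is a proper convex function of the twist about $c_0'$, with minimum below $100K$. Choose that twist, smoothly in $\theta$, so that $c_0$ has length $100K$. Then graft by $K^2$ along all curves of $\mathcal P\cap\mathcal P'$, and call the result $\rho(\theta)$.

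Put $h_*=\frac1{d-1}-K^{-10}$. The entropy of $\rho(\theta)|Y_1$ is $\lesssim1/K$ at $\theta=K$. By (12), it exceeds $h_*$ for small $\theta$. Let $\theta_K$ be the largest $\theta$ at which it equals $h_*$, and set $\rho_K=\rho(\theta_K)$.

We consider two paths from $\rho_K$:

* the ray $t\mapsto\rho_K^t$, $t\ge0$, in the coordinates of $\mathcal P$;
* the full twist $t\mapsto z_{c_0'}+ta_{c_0'}$, $t\in[0,1]$, in the coordinates of $\mathcal P'$.

Along both, all $K_P\asymp K$, and both are uniformly adapted. Indeed, curves crossing $\mathcal P\cap\mathcal P'$ have $\ell\gtrsim K^2$. Curves inside one pair of pants are covered by Lemma 2(2). Nonperipheral curves in $Q$ have hyperbolic length $\gtrsim K$, and (20) applies to them. In particular, **the family $(\rho_K)$ is bounded**, by Corollary 9.

**Lemma 12.** *Both paths have length $\lesssim K^{-3}$.*

*Proof.* At each point, recentre the integers $k$ so that $|z_c|\le|z_c+ka_c|$. Put $\hat w(b)=K+|k|\epsilon_c$. We claim that
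$$\ell(\gamma)\ge(d-1)\sum_{b\in\gamma}\big(\Lambda(b)+2\delta_1\hat w(b)\big)\tag{21}$$
for a uniform $\delta_1>0$.

Only blocks at $c_1$ can have $\Lambda>1$, and only if $\epsilon_{c_1}\le1$. So by Lemma 3 we may assume $\epsilon_{c_1}\le1$. Cut out the blocks crossing $c_1$. By (10), each satisfies
$$D\ge(d-1)\Lambda+(K^2+|k|\epsilon_{c_1})/C.$$
The term $K^2$ absorbs all errors $O(K)$ at the cuts.

In the remaining words, replace $k$ by $d$ in each block at $c_1$ with $k>d$, one block at a time. By Lemma 1, each replacement lowers $\log(uMv)$ by at least $(d-1)\Lambda+k\epsilon_{c_1}/d-C$. By Lemma 3 and (4), each resulting word has $D\ge\sum w/C-CK$. Adding these estimates proves (21). If $\gamma$ does not cross $c_1$, apply the same argument to its powers.

Let $\varphi=(1+K^{-10})\Lambda+\delta_1\hat w$. Then $\sum_be^{-\varphi(b)}\le CK^{10}e^{-\delta_1K}\le1$. So (7) gives $h\le m(\varphi)$. On the other hand, (21) gives $m(\Lambda)+2\delta_1m(\hat w)\le\frac1{d-1}$. Subtracting yields
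$$K\,m(\Sigma)\lesssim E:=\frac1{d-1}-h+K^{-10}.\tag{22}$$

*The twist.* Here $|X|\lesssim K$ and $\dot X=0$. So $|\dot E|=h|p|\lesssim Km(\Sigma)\lesssim E$. Initially $h\ge h_*$, so $E\le2K^{-10}$. Gronwall's inequality and (22) give $m(\Sigma)\lesssim K^{-11}$ throughout. By Lemma 4, $|p|,m(\ddot\ell)\lesssim K^{-9}$. By (2), the length is $\lesssim K^{-4}$.

*The ray.* The restriction to $Y_1$ is unchanged, so $h\ge h_*$ and $m(\Sigma)\lesssim K^{-11}$. We have $\dot X=0$. Also $X=O(1)$ on blocks crossing $c_0$, and $X=0$ on all others. So $|p|,m(\ddot\ell)\lesssim F$, where $F\le m(\Sigma)$ is the measure of the blocks crossing $c_0$.

Since $c_0$ separates, each crossing direction has measure $F/2$. Estimate each by (5) and multiply the two estimates. The factors $\bar\nu$ and $\nu$ pair up within each of the two adjacent pants, and each pair has product at most $e^{CK}$. Crossing blocks have $D\ge(t+|k|K)/C-CK$, by (10). Hence
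$$F^2\le e^{CK}\Big(\sum_{b\text{ crossing }c_0}e^{-hD(b)}\Big)^2\le e^{C'K-t/C'}.$$
Apply (2) on unit intervals, using $F\lesssim K^{-11}$ for $t\le K^2$ and the last bound for $t\ge K^2$. The total length is $\lesssim K^{-3}$. ∎

### 7.3 Conclusion

We show that $\operatorname{dist}(\rho_K,\phi\rho_K)\lesssim K^{-3}$ for each generator $\phi$. For the twist about $c_0'$, this is Lemma 12.

Fix $K$, and write $\rho\sim\rho'$ if $\operatorname{dist}(\rho^T,\rho'^T)\to0$ as $T\to\infty$. The other generators commute with grafting along $c_0$. By the bound on the ray in Lemma 12, it suffices to prove $\rho_K\sim\phi\rho_K$. In the paths below we prescribe the restrictions to $Y_1$ and $Y_2$, and interpolate $z_{c_0}$ arbitrarily.

Suppose $\phi$ is supported in $Y_2$. The restriction $\rho_K|Y_2$ is standard, so Lemmas 10 and 11 give $\rho_K\sim\phi\rho_K$.

Suppose $\phi$ is supported in $Y_1$. Keeping $Y_1$ fixed, pinch an interior pants curve of $Y_2$ until the entropy of $Y_2$ first reaches $h_*$. This happens by (12). Call the result $\rho'$. By Lemma 10, $\rho_K\sim\rho'$.

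Now keep $Y_2$ fixed and deform $Y_1$ in three stages. First increase $\theta$ from $\theta_K$ to $K$. Then follow the path of Lemma 11. Finally, follow the image under $\phi$ of the first stage, in reverse. The entropy of $Y_1$ is below $h_*$ except at the two ends. So Lemma 10 gives $\rho'\sim\phi\rho'$, and hence
$$\rho_K\sim\rho'\sim\phi\rho'\sim\phi\rho_K.$$

Every mapping class is a product of generators, and these act by isometries. So $\operatorname{dist}(\rho_K,\phi\rho_K)\to0$ as $K\to\infty$, for every $\phi\in\mathrm{Mod}(S)$. The family $(\rho_K)$ is bounded. This proves Theorem B, and with it the Main Theorem. ∎

## References

[ABC+] J. E. Andersen, G. Borot, S. Charbonnier, A. Giacchetto, D. Lewański, C. Wheeler, *On the Kontsevich geometry of the combinatorial Teichmüller space*, arXiv:2010.11806.

[ACR] T. Aougab, M. Clay, Y. Rieck, *Thermodynamic metrics on outer space*, Ergodic Theory Dynam. Systems 43 (2023).

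[BCLS] M. Bridgeman, R. Canary, F. Labourie, A. Sambarino, *The pressure metric for Anosov representations*, Geom. Funct. Anal. 25 (2015).

[BCS] M. Bridgeman, R. Canary, A. Sambarino, *An introduction to pressure metrics for higher Teichmüller spaces*, Ergodic Theory Dynam. Systems 38 (2018).

[BD] F. Bonahon, G. Dreyer, *Parameterizing Hitchin components*, Duke Math. J. 163 (2014).

[BHMM] P.-L. Blayac, U. Hamenstädt, T. Marty, A. E. Monti, *Hitchin grafting representations II: Dynamics*, arXiv:2407.07748.

[Ca] R. Canary, *Hitchin representations of Fuchsian groups*, arXiv:2110.01043.

[CDPW] L. Carvajales, X. Dai, B. Pozzetti, A. Wienhard, *The triangular metric on projective surfaces*, arXiv preprint, October 2026.

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[FHJZ] E. Fioravanti, U. Hamenstädt, F. Jäckel, Y. Zhang, *The pressure metric on quasi-Fuchsian space*, as reported in [BHMM] and presented at the Institut Henri Poincaré, June 2025.

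[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[Gu] S. Gupta, *Length-convexity and domination for Hitchin representations*, arXiv:2610.24606.

[La] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

[Lu] F. Luo, *On Teichmüller spaces of surfaces with boundary*, Duke Math. J. 139 (2007).

[Ma] H. Masur, *The extension of the Weil–Petersson metric to the boundary of Teichmüller space*, Duke Math. J. 43 (1976).

[MZ] G. Martone, T. Zhang, *Positively ratioed representations*, Comment. Math. Helv. 94 (2019).

[PS] R. Potrie, A. Sambarino, *Eigenvalues and entropy of a Hitchin representation*, Invent. Math. 209 (2017).

[Sa] A. Sambarino, *Quantitative properties of convex representations*, Comment. Math. Helv. 89 (2014).

[Zh] T. Zhang, *Degeneration of Hitchin representations along internal sequences*, Geom. Funct. Anal. 25 (2015).
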